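\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\O{{\cal O}}
\def\L{{\cal L}}
\def\G{{\cal G}}
\newcommand{\head}[1]{\vskip 0.1in\noindent{\bf #1 }}

\begin{document}

\begin{center}
{\LARGE Symplectic Calabi-Yau structures on six-manifolds\\[4pt] with second Betti number one}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

This paper is concerned with the existence and uniqueness of symplectic forms on a given closed 6-manifold. A symplectic form provides an almost complex structure and a class $x\in H^2$ with $x^3\neq 0$. No other obstruction to existence is known in dimension six (see \cite{Sa}, \cite{Mi}). Eliashberg and Murphy \cite{EM} showed that these conditions suffice if one allows a conical singular point. Uniqueness is known to fail: Ruan \cite{R} used Gromov-Witten invariants to distinguish deformation classes of symplectic forms on products of 4-manifolds with $S^2$.

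Both problems are especially rigid when $b_2=1$. The symplectic class is then unique up to scale, so no curve or divisor can be made small. Products, bundles and blow-ups are all excluded. In the K\"ahler category there is a finiteness theorem: a closed manifold with $b_2=1$ carries only finitely many deformation families of K\"ahler structures \cite{K}. We consider two questions. Which 6-manifolds with $b_2=1$ are symplectic? Does the finiteness theorem hold for symplectic structures? We answer the first question for a large region of diffeomorphism types, and we show that the answer to the second is no.

\head{Definition 1.1:}{\it A closed, oriented, simply connected, spin 6-manifold $M$ with torsion free homology has type $(N,P,g)$ if $H^2(M,\Z)=\Z x$ and}
$$x^3=N>0,\qquad p_1(M)\cdot x=-P,\qquad b_3(M)=2g.\leqno(1.1)$$

By Wall's theorem \cite[Theorem 5]{W}, the type determines the pair $(M,x)$ up to diffeomorphism, and a type occurs if and only if
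$$4N+P\equiv 0\pmod{24}.\leqno(1.2)$$
A symplectic form is called {\em Calabi-Yau} if $c_1=0$. Our first result is the following.

\head{Theorem A}{\it There is a constant $C$ with the following property. If
$$C\,N^{2/3}\leq P\leq N/3,\leqno(1.3)$$
then for every $g\geq 0$, every manifold of type $(N,P,g)$ carries a symplectic Calabi-Yau form in the class $x$.}
\vskip 0.1in

The condition on the Pontryagin class disappears if we only prescribe the homotopy type.

\head{Corollary A.1:}{\it There is a constant $N_0$ such that every manifold of type $(N,P,g)$ with $N\geq N_0$ is homotopy equivalent to a symplectic Calabi-Yau manifold.}
\vskip 0.1in

Suppose that $\omega$ is a symplectic Calabi-Yau form on such a manifold. We define the {\em number of lines} $\ell(\omega)$ to be the genus zero Gromov-Witten invariant of the generator of $H_2(M,\Z)$ of positive area. It is unchanged by deformations of $\omega$ and by diffeomorphisms.

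\head{Theorem B}{\it In Theorem A, the form can be chosen so that $\ell(\omega)$ is any prescribed integer.}

\head{Corollary B.1:}{\it Every manifold whose type satisfies (1.3) carries infinitely many cohomologous symplectic Calabi-Yau forms, no two of which are related by deformations and diffeomorphisms. In particular, there are simply connected manifolds with the integral homology groups of $\C\P^3$ which carry infinitely many inequivalent symplectic structures.}
\vskip 0.1in

Theorem A is not a complete solution of the existence problem for $b_2=1$. It says nothing about non-spin manifolds, about small $N$, or about $P\leq 0$. In particular it does not apply to $\C\P^3$ itself, which has type $(1,-4,0)$. We do not claim that either bound in (1.3) is sharp.

The idea of the proof is as follows. We join two copies of the complement of a quartic surface in $\C\P^3$ by a neck with a Hamiltonian circle action. The reduced spaces are K3 surfaces, and the reduced symplectic classes form a polygonal path in the positive cone of the K3 lattice. Each corner of the path corresponds to a fixed surface. Since a K3 surface has $b^+=3$, we may use a different complex structure at each corner, and the path need not lie in any Picard lattice. With 22 corners it can span the whole K3 lattice, and then the resulting manifold has $b_2=1$ and torsion free homology. Finally we move the corners in an isotropic direction. Under this operation $N$, $P$, $g$ and the number of lines all change linearly, and we can solve for them.

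Non-K\"ahler symplectic Calabi-Yau 6-manifolds were sought by Smith, Thomas and Yau \cite{STY} using conifold transitions. Fine and Panov constructed a simply connected example \cite{FP1}, and later examples with arbitrary fundamental group and large Betti numbers \cite{FP2}. Akhmedov \cite{A} gave constructions by symplectic sums. The aim in these papers is not to realize a prescribed diffeomorphism type. We are not aware of a published example of a closed manifold with $b_2=1$ and infinitely many inequivalent symplectic structures.

Our construction combines several known ideas. Building a 6-manifold from a path of reduced forms on a 4-manifold goes back to McDuff \cite{Mc}, and Tolman \cite{To} used K3 surfaces with varying complex structure for this purpose. Gluing two 3-folds along anticanonical K3 surfaces is the symplectic form of the smoothings of Kawamata-Namikawa \cite{KN} and Tyurin \cite{Ty}. Hashimoto and Sano \cite{HS} twisted such a gluing by an automorphism to obtain non-K\"ahler complex Calabi-Yau 3-folds. The number of lines is computed by the gluing formula of Li and Ruan \cite{LR} (see also \cite{IP}).

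In section 2 we attach a symplectic manifold to a suitable sequence of lattice vectors. Its topology is determined in section 3 and its number of lines in section 4. The sequences are constructed in section 5. Section 6 contains the proofs of Theorems A and B.

\section{Symplectic surgery along K3 surfaces}

We first recall the surgery that we need. Let $Y_1,Y_2$ be closed symplectic 6-manifolds. Suppose that they contain symplectomorphic copies of a symplectic 4-manifold $S$, with opposite normal Euler classes. Replace each copy of $S$ by its normal circle bundle and identify the two boundaries. The result is the {\em symplectic sum} \cite{G}, \cite{MW}. It has a Hamiltonian circle action near the gluing hypersurface, and the {\em symplectic cut} \cite{L} along this hypersurface gives back $Y_1$ and $Y_2$. Moving the cut through regular levels of a free Hamiltonian circle action changes the pairs $(Y_i,S)$ by a deformation. The symplectic class of the sum is the pull-back of the pair of symplectic classes under the collapsing map to $Y_1\cup_S Y_2$.

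\head{Example 2.1:} Let $\sigma_t$, $t_0\leq t\leq t_1$, be a smooth family of symplectic forms on $S$. Suppose that $[\dot\sigma_t]=n$ is a constant integral class. There is a circle bundle over $S$ with a smooth family of connection forms $\theta_t$ such that $d\theta_t=\dot\sigma_t$. On the product of this bundle with $[t_0,t_1]$, the form
$$\sigma_t+dt\wedge\theta_t\leqno(2.1)$$
is closed and nondegenerate \cite{Mc}. Cutting at both ends gives a sphere bundle over $S$, which we call a {\em collar}. It has two symplectic sections $(S,\sigma_{t_0})$ and $(S,\sigma_{t_1})$, with normal Euler classes $-n$ and $n$.
\vskip 0.1in

From now on $S$ is the oriented 4-manifold underlying a K3 surface, and $\Lambda=H^2(S,\Z)$. We identify homology and cohomology by Poincar\'e duality. Given $u_0,\dots,u_{23}\in\Lambda$, let $u(t)$, $0\leq t\leq 23$, be the piecewise linear path with $u(k)=u_k$, and put
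$$n_k=u_{k+1}-u_k,\qquad \delta_k=n_{k-1}-n_k=2u_k-u_{k-1}-u_{k+1}.\leqno(2.2)$$

\head{Definition 2.2:}{\it The sequence $u=(u_0,\dots,u_{23})$ is admissible if the following conditions hold.
\begin{description}
\item[(1)] There are $H,H'\in\Lambda$ of square $4$ and an integer $q\geq 5$ such that
$$u_0=(q-4)H,\quad u_1=qH,\quad u_{22}=qH',\quad u_{23}=(q-4)H'.$$
\item[(2)] $H,H',u_2,\dots,u_{21}$ is a basis of $\Lambda$.
\item[(3)] $u(t)^2>0$ for all $t$.
\item[(4)] For $1\leq k\leq 22$, the class $\delta_k$ is primitive, $\delta_k^2=2g_k-2$ with $g_k\geq 0$, and $u_k\cdot\delta_k\geq 2$.
\end{description}}

We use the Torelli theorem in the following form (\cite[Chapter 12]{B}, \cite{AV}). Let $\G$ be the space of positive definite 3-planes in $\Lambda\otimes\R$ which are not orthogonal to any vector of $\Lambda$ of square $-2$. Assign to a Ricci-flat metric of volume one on $S$ the space $\Pi$ of its self-dual harmonic forms. This identifies each component of the space of such metrics, modulo isotopy, with $\G$. In particular, a smooth path in $\G$ lifts to a smooth family of metrics, starting from any lift of its initial point.

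The forms in $\Pi$ are parallel. Each nonzero $\kappa\in\Pi$ is a K\"ahler form for a complex structure $I_\kappa$. A real class has type $(1,1)$ for $I_\kappa$ exactly when its orthogonal projection to $\Pi$ is a multiple of $\kappa$. A form $\sigma\in\Pi$ tames $I_\kappa$ if $\sigma\cdot\kappa>0$, since its $(1,1)$-part is then a positive multiple of $\kappa$.

\head{Lemma 2.3:}{\it Let $u$ be admissible. There is a continuous family of symplectic forms $\sigma_t$, $\frac12\leq t\leq\frac{45}{2}$, smooth in $t$ between consecutive integers, with $[\sigma_t]=u(t)$ and the following properties.
\begin{description}
\item[(i)] For $1\leq k\leq 22$, the form $\sigma_k$ tames a complex structure $I_k$ with Picard group $\Z\delta_k$. The class $\delta_k$ is represented by a smooth connected $I_k$-holomorphic curve $C_k$ of genus $g_k$.
\item[(ii)] $(S,\sigma_{1/2})$ and $(S,\sigma_{45/2})$ are symplectomorphic to smooth quartics in $(\C\P^3,(q-2)\omega_{FS})$. The hyperplane classes are $H$ and $H'$ respectively.
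\end{description}}

\noindent{\bf Proof:} Let $w$ be a real class with $w^2>0$. The positive 3-planes containing $w$ form a connected manifold. For $0\neq z\in w^\perp$, the condition $z\perp\Pi$ defines a submanifold of it which is empty or has codimension two.

Let $\delta\in\Lambda$ be primitive with $w\cdot\delta>0$. We can therefore choose $\Pi\in\G$ containing $w$ and orthogonal to none of the countably many vectors
$$\lambda-\frac{\lambda\cdot w}{\delta\cdot w}\,\delta,\qquad \lambda\in\Lambda\setminus\Z\delta.\leqno(2.3)$$
Let $\kappa$ be the projection of $\delta$ to $\Pi$. Then $w\cdot\kappa>0$ and $\delta\cdot\kappa>0$. If $\lambda\in\Lambda$ projects to $c\kappa$, then $\lambda-c\delta\perp\Pi$ and $c=\lambda\cdot w/\delta\cdot w$. Hence the Picard group of $I_\kappa$ is $\Z\delta$.

Make this choice for $(w,\delta)=(u_k,\delta_k)$, for $(u(\frac12),H)$ and for $(u(\frac{45}{2}),H')$. Join consecutive chosen planes by smooth paths $\Pi_t$ with $u(t)\in\Pi_t$. In the space of pairs $(t,\Pi)$ with $u(t)\in\Pi$, the vectors of square $-2$ define a locally finite family of submanifolds of codimension at least two. So generic paths stay in $\G$. Lift them one after another to families of metrics, and let $\sigma_t$ be the harmonic representative of $u(t)$.

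At $t=k$, the class $\delta_k$ is effective by Riemann-Roch. All members of $|\delta_k|$ are reduced and irreducible, because $\delta_k$ generates the Picard group. If $\delta_k^2=-2$, the unique member is a smooth rational curve. If $\delta_k^2=0$, there are at least two members and they are disjoint, so there are no base points. If $\delta_k^2>0$, there are no base points by \cite{SD}. Bertini's theorem now gives (i).

At $t=\frac12$, the Picard group is generated by the ample class $H$ of square 4, which is very ample by \cite{SD}. The form $\sigma_{1/2}$ is K\"ahler and lies in the class $(q-2)H$. By Moser's theorem it is isotopic to the restriction of $(q-2)\omega_{FS}$. The other end is treated in the same way. $\Box$
\vskip 0.1in

Next we construct the piece which corresponds to the corner at $t=k$. Let $s$ be a holomorphic section of $\O(C_k)$ defining $C_k$. Choose a Hermitian line bundle $L_1$ with $c_1(L_1)=n_{k-1}$ and any unitary connection on it. Put $L_2=L_1^{-1}\otimes\O(C_k)$, using a Chern connection on $\O(C_k)$. Thus $c_1(L_2)=-n_k$. The connections and $I_k$ define almost complex structures on the sphere bundles $\overline L_i=\P(L_i\oplus\C)$ and on their fiber product. Let
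$$B_k=\mbox{closure of }\{(z_1,z_2)\mid z_1\otimes z_2=s\}\subset\overline L_1\times_S\overline L_2.\leqno(2.4)$$
The tensor product map preserves horizontal spaces, and $s$ is holomorphic and transverse to zero. Hence $B_k$ is an almost complex submanifold, and the projection $\pi:B_k\to(S,I_k)$ is pseudo-holomorphic. There are two disjoint sections
$$S_-=\{z_1=\infty,\ z_2=0\},\qquad S_+=\{z_1=0,\ z_2=\infty\},$$
with normal Euler classes $-n_{k-1}$ and $n_k$. The fiber of $\pi$ over a point of $C_k$ consists of two spheres $F_-,F_+$. The sphere $F_\pm$ meets $S_\pm$ once and misses $S_\mp$. The other fibers are smooth spheres.

The projection to $\overline L_1$ exhibits the smooth manifold $B_k$ as the blow-up of $\overline L_1$ along the copy of $C_k$ in the zero section. The proper transform of the zero section is $S_+$. Therefore $B_k$ is simply connected, $\chi(B_k)=50-2g_k$, and
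$$H^2(B_k,\Z)=\pi^*\Lambda\oplus\Z[S_-]\oplus\Z[S_+],\qquad H^3(B_k,\Z)=\Z^{2g_k}.\leqno(2.5)$$
The first Chern class of the fiber product is the sum of the four divisors $\{z_i=0\}$, $\{z_i=\infty\}$. The class of $B_k$ is $\{z_1=0\}+\{z_2=0\}$. By adjunction,
$$c_1(B_k)=[S_-]+[S_+].\leqno(2.6)$$

\head{Lemma 2.4:}{\it For small $\tau>0$, the almost complex structure of $B_k$ is tamed by a symplectic form in the class $\pi^*u_k+\tau([S_-]+[S_+])$ whose restriction to $S_\pm$ is isotopic to $\sigma_{k\pm\tau}$.}
\vskip 0.1in
\noindent{\bf Proof:} Let $\eta_i$ be a closed 2-form on $\overline L_i$ which is dual to the section at infinity and positive on the fibers. Since $\sigma_k$ tames $I_k$, the form $\pi^*\sigma_k+\tau(\eta_1+\eta_2)$ tames the almost complex structure of the fiber product for small $\tau$. Restrict it to $B_k$. Its restriction to $S_\pm$ has class $u(k\pm\tau)$ and tends to $\sigma_k$ as $\tau\to0$. The same is true of $\sigma_{k\pm\tau}$. So Moser's theorem applies to the segment between these two forms. $\Box$
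\vskip 0.1in

Fix a small $\tau$. Take the collars of the family $\sigma_t$ over the intervals $[k-\frac12,k-\tau]$ and $[k+\tau,k+\frac12]$. Let $Y_k$ be the symplectic sum of $B_k$ with these two collars, and denote the two remaining sections again by $S_\pm$. Moving the cuts through the collars shows that $(Y_k,S_-,S_+)$ is deformation equivalent to $(B_k,S_-,S_+)$. We identify them as smooth manifolds. The symplectic class of $Y_k$ is
$$\pi^*u_k+\tfrac12([S_-]+[S_+]).\leqno(2.7)$$

Let $Y_0$ and $Y_{23}$ be the copies of $(\C\P^3,(q-2)\omega_{FS})$ in Lemma 2.3 (ii), with quartics $S_+\subset Y_0$ and $S_-\subset Y_{23}$. Their normal Euler classes are $4H=n_0$ and $4H'=-n_{22}$. Thus for $0\leq k\leq22$, both $S_+\subset Y_k$ and $S_-\subset Y_{k+1}$ are copies of $(S,\sigma_{k+1/2})$, and their normal Euler classes are $n_k$ and $-n_k$.

\head{Definition 2.5:}{\it $(M_u,\omega_u)$ is the symplectic sum of $Y_0,Y_1,\dots,Y_{23}$ along these 23 copies of $S$.}

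\section{The topology of the sum}

For a sequence $u$ satisfying condition (1) of Definition 2.2, put
$$N(u)=2q^3+\sum_{k=1}^{21}(u_k^2+u_k\cdot u_{k+1}+u_{k+1}^2),\leqno(3.1)$$
$$P(u)=24q+1008+2\sum_{k=1}^{22}u_k\cdot\delta_k.\leqno(3.2)$$

\head{Proposition 3.1:}{\it If $u$ is admissible, then $M_u$ has type $(N(u),P(u),\sum g_k)$. Moreover $[\omega_u]=x$ and $c_1(\omega_u)=0$.}
\vskip 0.1in
\noindent{\bf Proof:} We write $M=M_u$ and use integer coefficients.

\head{Step 1.} Each $Y_k$ is simply connected. So the fundamental group of the complement of its distinguished divisors is normally generated by their meridians. For $1\leq k\leq22$, the meridians bound discs in $F_\pm$. The meridians in $Y_0$ and $Y_{23}$ are identified with meridians in $Y_1$ and $Y_{22}$. By van Kampen's theorem, $M$ is simply connected.

\head{Step 2.} Let $Z=Y_0\cup_S\dots\cup_SY_{23}$ and let $\varphi:M\to Z$ be the collapsing map. Consider the Mayer-Vietoris map
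$$\rho:\bigoplus_{k=0}^{23}H^2(Y_k)\longrightarrow\Lambda^{23}.$$
By (2.5), its cokernel is the quotient of $\Lambda$ by $H,H',n_0,\dots,n_{22}$. This is zero by condition (2). Since $H^1(S)=H^3(S)=0$, we obtain $H^2(Z)=\ker\rho$ and $H^3(Z)=\bigoplus H^3(Y_k)$. The first group has rank $2+22\cdot24-23\cdot22=24$, and the second is free.

The fibers of $\varphi$ are circles over the 23 copies of $S$, and points elsewhere. Hence the Leray spectral sequence gives exact sequences
$$0\to\Z^{23}\to H^2(Z)\stackrel{\varphi^*}{\longrightarrow}H^2(M)\to0,\qquad 0\to H^3(Z)\to H^3(M)\to\Lambda^{23}.\leqno(3.3)$$
So $H^2(M)\cong\Z$ and $H^3(M)$ is free. By duality, all the homology of $M$ is torsion free. Furthermore,
$$\chi(M)=8+\sum_{k=1}^{22}(50-2g_k)-46\cdot24=4-2\sum g_k.$$
Hence $b_3(M)=2\sum g_k$.

\head{Step 3.} For $0\leq k\leq22$, let $\xi_k\in H^2(Z)$ be equal to $[S_+]$ on $Y_k$, to $-[S_-]$ on $Y_{k+1}$, and to zero elsewhere. The corresponding line bundle is trivial away from the $k$-th copy of $S$. The gluing reverses the orientation of the normal circles, so the trivializations on the two sides agree, up to homotopy, along the gluing hypersurface. Thus $\varphi^*\xi_k=0$. These 23 classes are independent, so they span $\ker\varphi^*$ over $\Q$.

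Define $\tilde x\in H^2(Z)$ by
$$\tilde x|_{Y_0}=qH,\quad \tilde x|_{Y_k}=\pi^*u_k+[S_+]\ \ (1\leq k\leq21),\quad \tilde x|_{Y_{22}}=\pi^*u_{22},\quad \tilde x|_{Y_{23}}=qH',\leqno(3.4)$$
where $H,H'$ also denote the hyperplane classes of $Y_0,Y_{23}$. Put $x=\varphi^*\tilde x$. By (2.7), the symplectic class of $Z$ is $\tilde x-\frac12(\xi_0+\dots+\xi_{21}-\xi_{22})$. So $[\omega_u]=x$.

Consider the cycle in $Z$ which is the sum of $F_+\subset Y_1$ and $F_-\subset Y_2$. Every $\xi_k$ vanishes on it, so it defines a homomorphism $H^2(M)\to\Z$. This homomorphism takes the value 1 on $x$. Therefore $x$ is a generator.

\head{Step 4.} The first Chern class of a symplectic sum is the pull-back of the classes $c_1(Y_k)-[D_k]$, where $D_k$ is the union of the distinguished divisors of $Y_k$ (see \cite[section 2]{IP}). These classes vanish, by (2.6) and because a quartic is anticanonical. So $c_1(\omega_u)=0$, and $M$ is spin.

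The pair $(M,x)$ is bordant to the disjoint union of the pairs $(Y_k,\tilde x)$. To obtain the bordism, take $\coprod Y_k\times[0,1]$ and attach, for each copy of $S$, the product of its normal disc bundle with an interval. The result is homotopy equivalent to $Z$. Hence $x^3$ and $p_1\cdot x$ can be computed piece by piece.

We have $(\pi^*u_k+[S_+])^3=3u_k^2+3u_k\cdot n_k+n_k^2$, which gives $x^3=N(u)$. Let $\Sigma\subset S$ be a surface transverse to $C_k$. Then $\pi^{-1}(\Sigma)$ is a sphere bundle over $\Sigma$, blown up once for each point of $\Sigma\cap C_k$, with orientation given by the sign of the intersection. Its signature is $-\Sigma\cdot\delta_k$, and its normal bundle is pulled back from $\Sigma$. The signature theorem, applied to $\pi^{-1}(\Sigma)$ and to $S_+$, gives
$$p_1(Y_k)\cdot\pi^*u_k=-3u_k\cdot\delta_k,\qquad p_1(Y_k)\cdot[S_+]=n_k^2-48.$$
Hence
$$p_1(M)\cdot x=8q-3\sum_{k=1}^{22}u_k\cdot\delta_k+\sum_{k=1}^{21}(n_k^2-48).$$
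Summation by parts shows that $\sum_{k=1}^{22}u_k\cdot\delta_k=32q+\sum_{k=1}^{21}n_k^2$. It follows that $p_1(M)\cdot x=-P(u)$. $\Box$

\section{A formula for the number of lines}

We use the gluing formula of \cite[Theorems 5.6--5.8 and Remark 5.9]{LR}. It expresses the sum of the Gromov-Witten invariants of $M$ over a fiber of $\varphi_*:H_2(M)\to H_2(Z)$ in terms of the relative invariants of the pieces. The terms are indexed by collections of relative stable maps to the $Y_k$ whose contact orders match along each copy of $S$. Each term is the product of the relative invariants, contracted with the diagonal class of $S$ at every contact point, and multiplied by the contact orders. In our case $\varphi_*$ is injective by (3.3), so the formula computes a single invariant of $M$.

\head{Proposition 4.1:}{\it If $u$ is admissible, then}
$$\ell(\omega_u)=\sum_{k=1}^{21}\delta_k\cdot\delta_{k+1}.\leqno(4.1)$$

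\noindent{\bf Proof:} Relative invariants are deformation invariant. So for $1\leq k\leq22$ we may compute them with the almost complex structure of $B_k$. Near $S_\pm$ this structure is given by a unitary connection on the normal bundle. Consider a nonzero term of the gluing formula for $\ell(\omega_u)$. Let $A_k\in H_2(Y_k)$ be its total class in $Y_k$, and put
$$d_k=A_k\cdot S_+=A_{k+1}\cdot S_-\geq0.$$
The classes $A_0,A_{23}$ have degrees $m_0,m_{23}\geq0$. Every relative stable map to $B_k$ projects to a holomorphic curve in $(S,I_k)$. By Lemma 2.3 (i), $\pi_*A_k=m_k\delta_k$ with $m_k\geq0$. Evaluating (3.4), we get
$$1=q(m_0+m_{23})+\sum_{k=1}^{22}m_k\,u_k\cdot\delta_k+\sum_{k=1}^{21}d_k.\leqno(4.2)$$
Since $q\geq5$ and $u_k\cdot\delta_k\geq2$, all the $m_k$ vanish. In particular $d_0=d_{22}=0$. Moreover $d_j=1$ for one $j$ with $1\leq j\leq 21$, and the other $d_k$ are zero. By (2.5), $A_j=[F_+]$, $A_{j+1}=[F_-]$, and the other $A_k$ are zero.

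A connected curve in $B_k$ of class $[F_\pm]$ projects to a point, so it is the sphere $F_\pm$ over a point $z\in C_k$. The map $d\pi$ identifies the normal bundle of this sphere, with its linearized Cauchy-Riemann operator, with the sheaf of $T_zS$-valued functions whose value at the node is tangent to $C_k$. This sheaf is $\O\oplus\O(-1)$. So the relative moduli space is regular and equal to $C_k$ with its complex orientation. Its evaluation map to $S_\pm$ represents $\delta_k$. The term belonging to $j$ is therefore $\delta_j\cdot\delta_{j+1}$. $\Box$

\section{Admissible sequences}

Write $\Lambda=U_0\oplus U_1\oplus U_2\oplus E$, where $E=E_8(-1)^2$ and $U_i$ has a basis $e_i,f_i$ with $e_i^2=f_i^2=0$ and $e_i\cdot f_i=1$. Put
$$H=2e_0+f_0,\qquad H'=H+e_1.\leqno(5.1)$$
Both classes have square 4. Let $\L\cong\Z^{20}$ be the group of integer sequences $y=(y_k)$ supported in $2\leq k\leq21$, with standard basis ${\bf 1}_2,\dots,{\bf 1}_{21}$. Put
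$$(Dy)_k=2y_k-y_{k-1}-y_{k+1},\qquad 1\leq k\leq22.$$
The image of $D$ consists of all $w\in\Z^{22}$ with $\sum w_k=\sum kw_k=0$. Hence $Dy$ can be prescribed arbitrarily on any subset of $\{1,\dots,22\}$ whose complement contains two consecutive integers.

We define $u_0,u_1,u_{22},u_{23}$ by condition (1), and we look for the other terms in the form
$$u_k=qH+p_ke_0+v_k+a_kf_1+b_ke_1+a'_kf_2+b'_ke_2,\qquad 2\leq k\leq21.\leqno(5.2)$$
Here $p,a,b,a',b'\in\L$ and $v\in\L\otimes E$. Then
$$\delta_k=r_k+(Dp)_ke_0+(Dv)_k+(Da)_kf_1+(Db)_ke_1+(Da')_kf_2+(Db')_ke_2,\leqno(5.3)$$
where $r_1=4H$, $r_{21}=-qe_1$, $r_{22}=4H+(q+4)e_1$, and the other $r_k$ are zero.

We take $p_k=(k-1)(22-k)/2$ for $2\leq k\leq 21$. Since $H\cdot e_0=1$, this gives
$$H\cdot\delta_1=H\cdot\delta_{22}=6,\qquad H\cdot\delta_k=1\quad(2\leq k\leq21).\leqno(5.4)$$
We define $a$ by the following table. Both $a_k$ and $(Da)_k$ vanish for the other values of $k$.
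{\small
$$\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|rrrrrrrrrrrrrrrr}
k&4&5&6&7&8&9&10&11&12&13&14&15&16&17&18&19\\ \hline
a_k&0&-1&-1&0&1&1&1&0&-1&-1&-1&-1&0&1&1&0\\
(Da)_k&1&-1&-1&0&1&0&1&0&-1&0&0&-1&0&1&1&-1
\end{array}$$}%
Thus $Da=\pm1$ on the set
$$I=\{4,5,6,8,10,12,15,17,18,19\},$$
and $Da=0$ on its complement $I'$ in $\{1,\dots,22\}$. Each of $I$ and $I'$ contains two consecutive integers.

\head{Lemma 5.1:}{\it One can choose $v,a',b',b$, independently of $q$, so that condition (2) holds and every $\delta_k$ is primitive of square $-2$. These properties persist if $b$ is replaced by $b+y$, where $y\in\L$ and $Dy=0$ on $I$. For each such choice, $u$ is admissible for all large $q$, and}
$$N(u)=2q^3+O(q^2),\qquad P(u)=O(q).\leqno(5.5)$$

\noindent{\bf Proof:} The classes $H,H'$ span the same sublattice as $H,e_1$. So condition (2) says that $p,a,a',b'$ and the 16 coordinate sequences of $v$ form a basis of $\L$.

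We have $(p_2,p_3)=(10,19)$ and $(a_2,a_3,a_6)=(0,0,-1)$. It follows that $p,a,{\bf 1}_5,{\bf 1}_{18}$ can be completed to a basis of $\L$. Take the 16 additional sequences as the coordinates of $v$. Note that $D{\bf 1}_5$ and $D{\bf 1}_{18}$ vanish on $I'$.

Choose $a'$ with $Da'=1$ on $I'$. After adding a multiple of ${\bf 1}_{18}$, we may assume that the coefficient of ${\bf 1}_{18}$ in $a'$, with respect to our basis, is 1. Then we can replace ${\bf 1}_{18}$ by $a'$ in the basis.

For $k\in I'$, the class $\delta_k$ has no $f_1$-component. Hence $\delta_k^2$ is the sum of $2(Db')_k$ and an even integer independent of $b,b',q$. Choose $b'$ so that $\delta_k^2=-2$ on $I'$. After adding a multiple of ${\bf 1}_5$ to $b'$, we can replace ${\bf 1}_5$ by $b'$ in the basis. Now condition (2) holds for every $b$.

For $k\in I$, the number $\delta_k^2$ is the sum of $2(Da)_k(Db)_k$ and an even integer independent of $b,q$. Choose $b$ so that $\delta_k^2=-2$ on $I$. Only the values of $Db$ on $I$ matter here. Each $\delta_k$ is primitive, since its coefficient of $f_1$ or of $f_2$ is $\pm1$.

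Now let $q\to\infty$. On $[1,21]$, the difference $u(t)-qH$ is bounded. On $[21,22]$, it is bounded modulo $e_1$, and $u(t)\cdot e_1=0$. So $u(t)^2=4q^2+O(q)$ on $[1,22]$, and clearly also on $[0,1]$ and $[22,23]$. Similarly, $\delta_k$ is bounded for $k\leq20$. For $k=21,22$, it is bounded modulo $e_1$, and $u_k\cdot e_1=\delta_k\cdot e_1=0$. Hence $u_k\cdot\delta_k=q\,H\cdot\delta_k+O(1)$ for every $k$. By (5.4), $u$ is admissible for large $q$, and (5.5) follows. $\Box$
\vskip 0.1in

For $y\in\L$, we write $u+ye_1$ for the sequence obtained by replacing $b$ with $b+y$. This operation preserves conditions (1) and (2), and it keeps each $\delta_k$ primitive. Let $a(t),y(t)$ be the piecewise linear interpolations of $a,y$, and put
$$\alpha(y)=\sum_ka_ky_k,\qquad\beta(y)=\sum_k(Da)_ky_k=\sum_ka_k(Dy)_k.$$

\head{Lemma 5.2:}{\it When $u$ is replaced by $u+ye_1$,}
$$\begin{array}{lcl}
u(t)^2&\mbox{\it increases by}&2a(t)y(t),\\[2pt]
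u_k\cdot\delta_k&\mbox{\it increases by}&a_k(Dy)_k+(Da)_ky_k,\\[2pt]
\delta_k\cdot\delta_l&\mbox{\it increases by}&(Da)_k(Dy)_l+(Da)_l(Dy)_k,\\[2pt]
(N(u),P(u))&\mbox{\it increases by}&(6\alpha(y)-\beta(y),\,4\beta(y)).
\end{array}\leqno(5.6)$$

\noindent{\bf Proof:} We have $e_1^2=0$ and $u_k\cdot e_1=a_k$ for all $k$. So $u_k\cdot u_l$ increases by $a_ky_l+a_ly_k$. This gives the first three lines. By (3.1), $N(u)$ increases by $\sum(4a_k+a_{k-1}+a_{k+1})y_k=6\alpha(y)-\beta(y)$. By (3.2) and the second line, $P(u)$ increases by $4\beta(y)$. $\Box$
\vskip 0.1in

We shall use the following four elements of $\L$. The entries which are not shown are zero.
{\small
$$\setlength{\arraycolsep}{4pt}
\begin{array}{c|l|l|c}
&\mbox{entries of }y&\mbox{entries of }Dy&(\alpha,\beta)\\ \hline
y^1&1,2,1\mbox{ at }8,9,10&-1,2,-1\mbox{ at }7,9,11&(4,2)\\
y^2&-1,-2,-2,-1\mbox{ at }12,13,14,15&1,-1,-1,1\mbox{ at }11,13,14,16&(6,2)\\
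y^3&-1,-2\mbox{ at }12,13&1,-3,2\mbox{ at }11,13,14&(3,1)\\
y^4&-4,-3,-2,-1\mbox{ at }3,4,5,6&4,-5,1\mbox{ at }2,3,7&(3,0)
\end{array}$$}%
In each case $Dy=0$ on $I$. The first two can be added any number of times without increasing $q$.

\head{Lemma 5.3:}{\it If a sequence $u$ as in Lemma 5.1 is admissible, then so is $u+(iy^1+jy^2)e_1$ for all integers $i,j\geq0$. The genera $g_k$ are unchanged, and $(N,P)$ increases by $i(22,8)+j(34,8)$.}
\vskip 0.1in
\noindent{\bf Proof:} The function $y^1(t)$ is supported in $[7,11]$, where $a(t)$ and $y^1(t)$ are nonnegative. The function $y^2(t)$ is supported in $[11,16]$, where $a(t)$ and $y^2(t)$ are nonpositive. So $u(t)^2$ does not decrease. Since $a_7=a_{11}=a_{16}=0$, the two tables show that $a_k(Dy)_k\geq0$ and $(Da)_ky_k\geq0$ for $y=y^1,y^2$ and all $k$. So $u_k\cdot\delta_k$ does not decrease. The remaining statements follow from (5.6). $\Box$

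\head{Lemma 5.4:}{\it Let $u$ be an admissible sequence as in Lemma 5.1, and let $g\geq0$ and $m$ be integers. Then $u-(g{\bf 1}_3+m{\bf 1}_2)e_1$ is admissible. It has the same $N$ and $P$ as $u$, and $\sum g_k=g$. For fixed $g$, the right hand side of (4.1) is equal to $m$ plus a constant.}
\vskip 0.1in
\noindent{\bf Proof:} Put $y=-g{\bf 1}_3-m{\bf 1}_2$. Then $y(t)=0$ for $t\geq4$ and $a(t)=0$ for $t\leq4$. Also $(Dy)_k=0$ for $k\geq5$ and $(Da)_k=0$ for $k\leq3$. By (5.6), the quantities $u(t)^2$, $u_k\cdot\delta_k$, $N$ and $P$ do not change.

Since $(Da)_4=1$ and $(Dy)_4=g$, the square $\delta_4^2$ becomes $2g-2$. The other squares remain $-2$. Finally, $m$ contributes $m,-2m,m$ to $(Dy)_1,(Dy)_2,(Dy)_3$. The only term of (4.1) affected by this is $\delta_3\cdot\delta_4$, which increases by $m$. $\Box$

\section{Proofs of the Main Theorems}

\noindent{\bf Proof of Theorem A}
\vskip 0.1in
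Let $\Gamma\subset\Z^2$ be the group of pairs $(N,P)$ satisfying (1.2). The map
$$(\alpha,\beta)\mapsto(6\alpha-\beta,4\beta)\leqno(6.1)$$
is an isomorphism from $\Z^2$ to $\Gamma$. The vectors $(4,2),(6,2)$ form a basis of $2\Z^2$. Hence their images $(22,8),(34,8)$ form a basis of $2\Gamma$. The vectors $(3,1),(3,0)$ form a basis of $\Z^2/2\Z^2$.

Fix one choice in Lemma 5.1, and denote the resulting sequence by $u^q$. There is a $q_0$ such that the four sequences
$$u^q+(\epsilon_3y^3+\epsilon_4y^4)e_1,\qquad\epsilon_3,\epsilon_4\in\{0,1\},\leqno(6.2)$$
are admissible for all $q\geq q_0$. Their invariants $(N(u),P(u))$ lie in $\Gamma$, by Proposition 3.1 and (1.2). By Lemma 5.2, they represent all four classes of $\Gamma/2\Gamma$ for each $q$.

Let $M$ have type $(N,P,g)$ and suppose that (1.3) holds. Put
$$T=\min(N,4P),\qquad q=\max\left(q_0,\left\lfloor\left(\frac{N-T}{2}\right)^{1/3}\right\rfloor\right).$$
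Then $3P\leq T\leq4P$ and $q=O(N^{1/3})$. Choose $u$ among the sequences (6.2) so that
$$(N',P')=(N-N(u),\,P-P(u))\in2\Gamma.$$
By (5.5),
$$N'=T+O(N^{2/3}),\qquad P'=P+O(N^{1/3}),\leqno(6.3)$$
with absolute implied constants. Since $P\geq CN^{2/3}$, a sufficiently large absolute constant $C$ ensures that
$$0<\tfrac{22}{8}P'\leq N'\leq\tfrac{34}{8}P'.$$
Therefore $(N',P')=i(22,8)+j(34,8)$ with integers $i,j\geq0$.

Lemma 5.3 now gives an admissible sequence with invariants $(N,P)$ and all $g_k=0$. Lemma 5.4 changes it to an admissible sequence $u'$ with the same invariants and with $\sum g_k=g$. By Proposition 3.1, $M_{u'}$ is a symplectic Calabi-Yau manifold of type $(N,P,g)$, with symplectic class $x$. By Wall's theorem, there is a diffeomorphism from $M$ to $M_{u'}$ which preserves $x$. $\Box$

\vskip 0.1in
\noindent{\bf Proof of Corollary A.1}
\vskip 0.1in
Two manifolds of types $(N,P,g)$ and $(N,P_1,g)$ are homotopy equivalent if $P\equiv P_1\pmod{48}$ (see \cite{W}, \cite{Z}). For large $N$, the interval $[CN^{2/3},N/3]$ contains an integer $P_1\equiv P\pmod{48}$. The pair $(N,P_1)$ satisfies (1.2), and Theorem A applies to the manifold of type $(N,P_1,g)$. $\Box$

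\vskip 0.1in
\noindent{\bf Proof of Theorem B}
\vskip 0.1in
In the last step of the proof of Theorem A, the integer $m$ of Lemma 5.4 was arbitrary. It has no effect on the type of $M_{u'}$. By Proposition 4.1 and Lemma 5.4, $\ell(\omega_{u'})$ is equal to $m$ plus a fixed integer. So it takes every integer value. $\Box$

\vskip 0.1in
\noindent{\bf Proof of Corollary B.1}
\vskip 0.1in
Along a path of symplectic forms, the symplectic class is a nonzero multiple of $x$. So the generator of $H_2$ of positive area does not change, and neither does its Gromov-Witten invariant. A symplectomorphism also preserves this invariant. Hence the forms given by Theorem B for different integers are inequivalent. For the last statement, take $g=0$. $\Box$

\end{document}
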